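\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{lem*}{Basic Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\def\bbg{\mathbb{G}}
\def\bbm{\mathbb{M}}
\def\bba{\mathbb{A}}
\def\cO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\fo{\mathfrak{o}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fm{\mathfrak{m}}
\def\bfr{\mathfrak{B}}
\def\vare{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Raghunathan's conjecture over algebraically closed constants]
{Raghunathan's conjecture for function fields over an algebraically closed field}
\author{Claude}
\date{Autonomous unpublished manuscript}

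\begin{abstract}
We prove Raghunathan's orbit closure conjecture for arithmetic quotients over the function field of a curve over an algebraically closed field of characteristic zero or of large characteristic. In the remaining characteristics we prove it under a separability condition. For semisimple groups we obtain an effective version with a polynomial rate. The spaces are not locally compact, and the proof uses deformation theory in place of ergodic theory. We deduce the Oppenheim conjecture over these fields and a density theorem for the product of two arithmetic groups.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statements of the main results}

Let $k$ be an algebraically closed field and put
$$\cO=k[t],\qquad F=k(t),\qquad K=k((t^{-1})).$$
The field $K$ is complete for the absolute value $e^{\deg}$. Let $\bbg\subset\SL_N$ be an algebraic group over $F$. We set $G=\bbg(K)$, $\Gamma=G\cap\SL_N(\cO)$ and $X=G/\Gamma$.

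A {\it polynomial curve} is a $K$-morphism $u:\bba^1\to\bbg_K$ with $u(0)=e$. A subgroup $H\subset G$ is {\it polynomially generated} if it is generated by sets $u(K)$, where the $u$ are polynomial curves. Any group generated by the $K$-points of split unipotent subgroups is of this kind. The {\it hull} of $H$ is the smallest closed $F$-subgroup scheme $\bbm\subset\bbg$ such that $H\subset M=\bbm(K)$.

We write $M^\circ$ for the set of elements of $M$ which can be joined to $e$ by an irreducible algebraic family over $k$, see \S\ref{ssfam}. It is an open normal subgroup of $M$. It equals $M$ when $\bbm$ is semisimple and simply connected.

\begin{thm}\label{main}
There is a number $p(N)\geq N$ such that the following holds if the characteristic of $k$ is zero or larger than $p(N)$. Let $H\subset G$ be generated by one parameter unipotent subgroups $\{\exp(sY):s\in K\}$. Let $g\in G$ and let $\bbm$ be the hull of $g^{-1}Hg$. Then
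$$\overline{Hg\Gamma}=gM^\circ\Gamma .$$
In particular the closure of every $H$-orbit in $X$ is a single orbit of a closed subgroup containing $H$.
\end{thm}

The theorem covers all function fields of curves over $k$ and all finite sets of places. Indeed, let $E$ be such a field and $S$ a finite nonempty set of places. Choose $t\in E$ whose set of poles is $S$. The ring of $S$-integers is then free over $\cO$, and $\prod_{\nu\in S}E_\nu=E\otimes_FK$. Restriction of scalars turns an $S$-arithmetic quotient over $E$ into a space $X$ as above, with $N[E:F]$ in place of $N$.

For Lie groups Raghunathan's conjecture is Ratner's theorem \cite{R91}, and the description of the closure by a rational hull appears in \cite{Sh}. The $S$-arithmetic theory over number fields is due to Ratner \cite{R95} and to Margulis and Tomanov \cite{MT}. Over function fields with {\it finite} constant field, Einsiedler and Mohammadi \cite{EM} classified joinings of maximal horospherical actions and deduced the conjecture for the diagonal subgroup of $G\times G$. Their paper is the starting point of this one. Further cases over finite constant fields concern horospherical groups \cite{M1}, orthogonal groups \cite{M2}, and measures invariant under semisimple and certain solvable groups \cite{EG,MS}.

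All these works depend on local compactness, through invariant measures or minimal sets. When $k$ is infinite there is no Haar measure, and bounded sequences need not have limit points. We are not aware of an earlier orbit closure theorem for general unipotent groups over $\mathbb{C}((t^{-1}))$ or $\overline{\mathbb{F}}_p((t^{-1}))$.

Theorem~\ref{main} will be derived from a statement which holds in every characteristic. For a polynomially generated group $H$ let
$$\fh=\{u'(0):\ u\mbox{ is a polynomial curve with }u(K)\subset H\}.$$
Curves can be multiplied, rescaled and conjugated, so $\fh$ is a $K$-vector space invariant under $\Ad(H)$.

\begin{thm}\label{general}
Let $k$ have any characteristic. Let $H$ be polynomially generated, with hull $\bbm$, and let $\fm=\Lie\bbm$. Assume that
\begin{itemize}
\item[$(*)$] no proper $\bbm$-invariant $F$-subspace $I\subset\fm$ satisfies $\fh\subset I\otimes_FK$.
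\end{itemize}
Then $\overline{H\Gamma}=M^\circ\Gamma$.
\end{thm}

Condition $(*)$ excludes inseparable situations such as the curve $s\mapsto(s,\alpha s^p)$ in the additive plane, with $\alpha\in K$ transcendental over $F$.

The proof is effective. The degree of a matrix or a tensor is the largest degree of its entries. For an $F$-subspace $W$ of $\fg=\Lie\bbg$ let $w_W$ be the exterior product of an $\cO$-basis of $W\cap\operatorname{Mat}_N(\cO)$. The group $G$ acts on these vectors through the adjoint representation.

\begin{thm}\label{effective}
Let $k$ have any characteristic and let $\bbg$ be semisimple and simply connected. Let $u:\bbg_a\to\bbg_K$ be a $K$-homomorphism such that the $G$-conjugates of $\xi=u'(0)$ span $\fg\otimes K$. Then there is $A>0$ with the following property. For all integers $n\geq1$ and $R\geq An$ and every $g\in G$, at least one of the following holds.
\begin{itemize}
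\item[(i)] For every $y\in G$ with $\deg y\leq n$ there are $s\in K$ and $\gamma\in\Gamma$ with
$$\deg s\leq R\quad\mbox{and}\quad\deg\bigl(u(s)g\gamma y^{-1}-1\bigr)\leq-n .$$
\item[(ii)] There is an $F$-subspace $W\subset\fg$, whose stabilizer is a proper subgroup of $\bbg$, such that for all $s$ with $\deg s\leq R$
$$\deg\bigl(u(s)gw_W\bigr)\leq An\quad\mbox{and}\quad\deg\bigl(\xi\wedge u(s)gw_W\bigr)\leq An-R .$$
\end{itemize}
\end{thm}

Thus a piece of orbit of length $T$ is dense at the scale $T^{-1/A}$, unless it stays close to a rational obstruction of small height. Alternative (ii) is modelled on the Diophantine condition of \cite{LMMS}. Polynomial rates for real groups have been obtained by very different means, see for instance \cite{LMW,LMY}.

We give two applications. The first is the analogue of Margulis' theorem on the Oppenheim conjecture \cite{Mar}; for finite constant fields see \cite{M2}. Counting arguments of Tsen--Lang type produce small values of forms \cite{SW}, whereas here every element of $K$ is approximated.

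\begin{cor}\label{oppenheim}
Assume the characteristic is not $2$. Let $Q$ be a nondegenerate quadratic form over $K$ in $N\geq3$ variables which is not proportional to a form over $F$. Then $Q(\cO^N)$ is dense in $K$.
\end{cor}

The second is the analogue of \cite[Theorem 1.2]{EM}, and holds in every characteristic.

\begin{cor}\label{product}
Let $\bbg_1,\bbg_2$ be simply connected, absolutely almost simple $F$-groups, with $G_i$ and $\Gamma_i$ as above. Let $\tau:\bbg_{1,K}\to\bbg_{2,K}$ be an isomorphism. Then each orbit of the graph of $\tau$ in $G_1/\Gamma_1\times G_2/\Gamma_2$ is closed or dense. If $\tau$ is not defined over $F$, then $\tau(\Gamma_1)\Gamma_2$ is dense in $G_2$.
\end{cor}

Two cases are not settled here. We do not prove the conjecture for finite constant fields: when $k=\overline{\mathbb{F}}_q$ and the data are defined over $\mathbb{F}_q$, the approximating elements we find may require an extension of the constants. We also do not treat groups in small characteristic for which $(*)$ fails.

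\subsection{The method}
Let $M(n)$ be the congruence subgroup of level $n$. We think of $M(n)\backslash M/(M\cap\Gamma)$ as a moduli space of bundles on the projective line with level structure at infinity, as in \cite{BL,H}. Its cotangent vectors are Higgs fields, that is, short vectors of a lattice in the dual of the Lie algebra. This picture and the deformation theory behind it are classical. We prove directly the little that we need of them.

Call a point {\it regular} if the orbit map of $H$ is a submersion there. The obstructions to regularity are short lattice vectors which annihilate $\fh$. A non-divergence argument moves all such vectors far from the origin, so the orbit contains points regular at any given level. One also finds regular points arbitrarily close to any target. Each of the two points gives a Zariski open subset of an irreducible variety. These subsets meet, and a common point yields an element of $H$ which carries the initial point close to the target.

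\section{Preliminaries and notation}

\subsection{Degrees}\label{ssdeg}
Let $\fo=k[[t^{-1}]]$. Topological terms refer to the absolute value of $K$ unless the Zariski topology is named. A {\it normed space} is a finite dimensional $K$-space with a chosen basis. The degree of a vector is the largest degree of its coordinates, and depends only on the $\fo$-span of the basis. Duals and exterior powers of normed spaces are normed. An injective linear map changes degrees by a bounded amount.

A {\it lattice} in an $F$-space is the $\cO$-span of a basis. We will use two elementary facts. The vectors of a lattice whose degree is at most a given number form a finite dimensional $k$-space. On a finite dimensional $k$-subspace of a normed space the degree takes finitely many values, since vectors of distinct degrees are independent over $k$.

\subsection{The hull}

\begin{lem}\label{hull}
Let $H$ be polynomially generated, with hull $\bbm$.
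\begin{itemize}
\item[(i)] $\bbm$ is smooth and connected.
\item[(ii)] An $F$-subspace of an $F$-representation of $\bbm$ is $\bbm$-invariant if its $K$-span is $H$-invariant.
\item[(iii)] $M\Gamma$ is closed in $G$, and each coset $M\gamma$, $\gamma\in\Gamma$, is open in $M\Gamma$.
\end{itemize}
\end{lem}

\begin{proof}
The extension $K/F$ is separable; in characteristic $p$ the element $t$ is a $p$-basis of both fields. By \cite[Lemma C.4.1]{CGP}, $\bbm$ has a smooth closed subgroup with the same points in every separable extension of $F$. Minimality shows that $\bbm$ is smooth. Polynomial curves lie in the identity component, so $\bbm$ is connected. For (ii), the stabilizer of the subspace is an $F$-subgroup scheme containing $H$.

A character is constant on a polynomial curve, so by minimality $\bbm$ has no nontrivial $F$-character. Chevalley's theorem now gives an $F$-representation of $\SL_N$ and a rational vector $w$ with stabilizer $\bbm$. The set $\Gamma w$ is contained in a lattice, hence it is closed and discrete. Since $M\gamma=\{g:g^{-1}w=\gamma^{-1}w\}$, we obtain (iii).
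\end{proof}

\subsection{Integral models}\label{ssmodel}
Until the end of \S\ref{secbasic}, $\bbm\subset\SL_N$ is any smooth connected $F$-group, $\fm$ is its Lie algebra and $\fm_K=\fm\otimes K$. Take the schematic closures of $\bbm$ in $\SL_N$ over $\cO$ and over $\fo$. Apply group smoothening \cite[\S7.1, Theorem 5]{BLR} at the finitely many primes where they are not smooth. This gives smooth affine group schemes $\cM$ over $\cO$ and $\cM_\infty$ over $\fo$, with generic fibres $\bbm$ and $\bbm_K$ and with morphisms to $\SL_N$. Put
$$\Gamma_0=\cM(\cO)\subset\SL_N(\cO),\qquad\Lambda=\Lie\cM\subset\fm .$$
Let $\Lambda^*\subset\fm^*$ be the dual lattice. We norm $\fm_K$ by a basis of $\Lie\cM_\infty$. The adjoint and coadjoint actions are written $gY$ and $g\phi$.

For $n\geq1$ and a $k$-algebra $T$ let
$$M(n,T)=\ker\Bigl(\cM_\infty\bigl(T[[t^{-1}]]\bigr)\to\cM_\infty\bigl(T[[t^{-1}]]/t^{-n}\bigr)\Bigr).$$
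Set $M(n)=M(n,k)$ and $\fm(n)=\{Y\in\fm_K:\deg Y\leq-n\}$. The group $M(n)$ acts isometrically on $\fm_K$. There is a constant $c$ such that for all $n\geq1$
\begin{equation}\label{compare}
\{g\in M:\deg(g-1)\leq-n-c\}\subset M(n)\subset\{g\in M:\deg(g-1)\leq-n\}.
\end{equation}
For the first inclusion, note that the coordinate ring of $\cM_\infty$ is generated by finitely many polynomials over $K$ in the entries of $g-1$, without constant term.

\subsection{Algebraic families}\label{ssfam}
Let $B$ be an affine $k$-variety. A {\it family} over $B$ is an element $\zeta\in\bbm\bigl(k[B]((t^{-1}))\bigr)$. It has a value $\zeta(b)\in M$ at each $b\in B(k)$, and these values have bounded degree.

Let $M^\circ$ be the set of $g\in M$ for which some family over an irreducible $B$ takes both values $e$ and $g$. A product of irreducible $k$-varieties is irreducible, so $M^\circ$ is a normal subgroup. Any two of its elements are values of one family over an irreducible variety. If $u$ is a polynomial curve in $\bbm$ and $s\in K$, then $z\mapsto u(zs)$ is a family over $\bba^1$. Hence $M^\circ$ contains every polynomially generated subgroup of $M$.

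\begin{lem}\label{open}
The group $M^\circ$ contains $M(1)$, and so is open. If $\bbm$ is semisimple and simply connected, then $M$ is polynomially generated and $M^\circ=M$.
\end{lem}

\begin{proof}
Let $g\in M(1)$ and $\pi=t^{-1}$. We construct compatible points $\zeta_j\in\cM_\infty(k[z,\pi]/\pi^j)$ which equal $e$ at $z=0$ and $g$ at $z=1$. Take $\zeta_1=e$. The point $\zeta_j$ and the two prescribed values modulo $\pi^{j+1}$ glue to a point over $k[z,\pi]/(\pi^{j+1},\pi^jz(z-1))$. By smoothness this point lifts to some $\zeta_{j+1}$. The limit is a family over $\bba^1$ joining $e$ to $g$.

The field $K$ is $C_1$ by \cite{L}, so every semisimple $K$-group is quasi-split, see \cite{St1} and \cite[8.6]{BS}. For a simply connected quasi-split group, the rational points are generated by those of the unipotent radicals of two opposite Borel subgroups \cite{St2}. These radicals are isomorphic to affine spaces over $K$. The second assertion follows.
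\end{proof}

\section{Polynomial maps and non-divergence}

A {\it ball of radius} $R\in\mathbb{Z}$ in $K^r$ is a set $\bfr=s_0+t^R\fo^r$. It is the disjoint union of balls of radius $R-1$ indexed by $k^r$, which we call its {\it children}. Let $P$ be a polynomial map of degree at most $\kappa$ from $K^r$ to a normed space, and write $P(s_0+s)=\sum P_\alpha s^\alpha$. As $k$ is infinite,
\begin{equation}\label{gauss}
\sup_{\bfr}\deg P=\max_\alpha\bigl(\deg P_\alpha+R|\alpha|\bigr).
\end{equation}
Indeed, if $P\neq0$, then after rescaling it reduces to a nonzero polynomial map on $k^r$. The right side of \eqref{gauss} is the value of $\deg P$ on each child where this reduction does not vanish. We record two consequences.
\begin{itemize}
\item[(a)] Given finitely many polynomial maps, there is a child of $\bfr$ on which the degree of each is constant and equal to its supremum on $\bfr$.
\item[(b)] Passing from $\bfr$ to any child lowers $\sup\deg P$ by at most $\kappa$. To see this, take $s_0$ in that child.
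\end{itemize}

The next lemma is a form of the non-divergence theorem of Dani, Kleinbock and Margulis which needs no measure. The use of flags comes from \cite{KM}; see also \cite{K,Gh}, and \cite{BdS} for the formulation through submodular functions.

Let $V$ be an $F$-space of dimension at most $d$, with a lattice $V_\cO$. For a subspace $\Delta\subset V$ let $w_\Delta$ be the exterior product of an $\cO$-basis of $\Delta\cap V_\cO$, with $w_0=1$.

\begin{lem}\label{nondiv}(cf.~\cite[\S\S4--5]{KM})
Let $E$ be a normed space. Let $\rho:K^r\to\operatorname{Hom}_K(V\otimes K,E)$ be a polynomial map of degree at most $D\geq1$, with $\rho(s)$ injective for every $s$. Put $\kappa=dD$. Let $\bfr$ be a ball and $\lambda$ a real number. Assume that for every $j\geq1$ and every subspace $\Delta\subset V$ of dimension $j$
$$\sup_{s\in\bfr}\deg\rho(s)w_\Delta\geq\lambda j+\kappa j^2 .$$
Then there is $s\in\bfr$ such that $\deg\rho(s)v\geq\lambda$ for all nonzero $v\in V_\cO$.
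\end{lem}

\begin{proof}
Write $\delta(\Delta)$ for the supremum and $f(j)=\lambda j+\kappa j^2$, so that $\delta(0)=f(0)=0$. We first show that
\begin{equation}\label{submod}
\delta(\Delta\cap\Delta')+\delta(\Delta+\Delta')\leq\delta(\Delta)+\delta(\Delta').
\end{equation}
By (a) the four suprema are attained at a common point $s$. Put $x=\rho(s)w_{\Delta\cap\Delta'}$. Extending a basis of $\Delta\cap\Delta'\cap V_\cO$, we write $\rho(s)w_\Delta=x\wedge y$ and $\rho(s)w_{\Delta'}=x\wedge y'$. Then $x\wedge y\wedge y'$ is a nonzero $\cO$-multiple of $\rho(s)w_{\Delta+\Delta'}$. Now \eqref{submod} follows from
$$\deg x+\deg(x\wedge y\wedge y')\leq\deg(x\wedge y)+\deg(x\wedge y').$$
This is the inequality $\deg(\bar y\wedge\bar y')\leq\deg\bar y+\deg\bar y'$ in the quotient of $E$ by the subspace corresponding to $x$.

Call $\Delta$ {\it critical} if $\delta(\Delta)<f(\dim\Delta)+\kappa$. Suppose two critical subspaces, of dimensions $a\geq b$, are not nested. Their intersection then has dimension $b-i$ with $i\geq1$. The hypothesis and \eqref{submod} give
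$$f(a+i)+f(b-i)<f(a)+f(b)+2\kappa .$$
But $f(a+i)+f(b-i)-f(a)-f(b)=2\kappa i(a-b+i)\geq2\kappa$. Hence the critical subspaces form a flag, and there are finitely many of them.

By (a), some child of $\bfr$ has the same value of $\delta$ as $\bfr$ at every critical subspace. By (b), the values at the other subspaces drop by at most $\kappa$. This child therefore satisfies the hypothesis of the lemma. Repeating the argument we obtain nested balls, all satisfying the hypothesis, which shrink to a point $s$. For a primitive $v\in V_\cO$ the function $\deg\rho(\cdot)v$ is constant near $s$, so $\deg\rho(s)v\geq f(1)\geq\lambda$. Every nonzero lattice vector is an $\cO$-multiple of a primitive one.
\end{proof}

\section{Regular points and the basic lemma}\label{secbasic}

A {\it pointed family} is a family $\theta$ over an affine space $\bba^r$ with $\theta(0)=e$. Its derivative at the origin is a $k$-linear map $d\theta:k^r\to\fm_K$.

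\begin{definition}
An element $g\in M$ is {\it $(n,\theta)$-regular} if
$$d\theta(k^r)+\fm(n)+g\Lambda=\fm_K .$$
\end{definition}

Regularity is tested by Serre duality on the projective line, which takes the following form. Let $\res:K\to k$ be the coefficient of $t^{-1}$.

\begin{lem}\label{duality}
The $k$-space $\fm_K/(\fm(n)+g\Lambda)$ is finite dimensional. Its dual consists of the functionals $\res\circ\,\phi$, where $\phi$ runs over
$$V_n(g)=\{\phi\in g\Lambda^*:\deg\phi\leq n-2\}.$$
The functional $\res\circ\,\phi$ vanishes on a $K$-subspace if and only if $\phi$ does.
\end{lem}

\begin{proof}
We have $K=\cO\oplus t^{-1}\fo$, and $\fm(n)$ is open, which gives the first claim. The $k$-linear functionals on $\fm_K$ with open kernel are exactly the maps $\res\circ\,\phi$ with $\phi\in\fm_K^*$. For $a\in K$ we have $\res(a\cO)=0$ if and only if $a\in\cO$. Also
\begin{equation}\label{resdeg}
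\res(at^R\fo)=0\quad\mbox{if and only if}\quad\deg a\leq-R-2 .
\end{equation}
The remaining claims follow.
\end{proof}

\begin{prop}\label{openness}
Let $\zeta$ be a family over $B$ and let $b_0\in B(k)$. Assume that $g=\zeta(b_0)$ is $(n,\theta)$-regular. Then each of the sets
\begin{gather*}
\{b\in B(k):\ \theta(z)\zeta(b)\in M(n)g\Gamma_0\mbox{ for some }z\in k^r\},\\
\{b\in B(k):\ \zeta(b)\in M(n)\theta(z)g\Gamma_0\mbox{ for some }z\in k^r\}
\end{gather*}
contains a Zariski neighbourhood of $b_0$.
\end{prop}

\begin{proof}
Define families over $\bba^r\times B$ by $(\alpha,\beta)=(\theta\zeta,g)$ for the first set, and by $(\alpha,\beta)=(\zeta,\theta g)$ for the second. In both cases $\alpha(0,b_0)=\beta(0,b_0)=g$. For a $k$-algebra $T$ let
$$\Sigma(T)=\bigl\{(z,b,\gamma)\in T^r\times B(T)\times\cM(T[t]):\ \alpha(z,b)\,\gamma\,\beta(z,b)^{-1}\in M(n,T)\bigr\},$$
where the product is taken in $\bbm(T((t^{-1})))$. The set in question is the projection of $\Sigma(k)$ to $B(k)$.

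\medskip
\textbf{\textit{Step 1:}} $\Sigma$ is an affine scheme of finite type over $k$.

Fix generators $f_1,\dots,f_l$ of the coordinate ring of $\cM$. For a point of $\Sigma(T)$ we have $\gamma=\alpha^{-1}\nu\beta$ with $\nu\in M(n,T)$. Hence the polynomials $f_i(\gamma)\in T[t]$ have degree bounded independently of $T$ and of the point. Their coefficients, together with $z$ and $b$, give finitely many coordinates. The equations of $\cM$ and the condition $\alpha\gamma\beta^{-1}\in M(n,T)$ say that certain Laurent coefficients vanish. Each of these is a polynomial in the coordinates.

\medskip
\textbf{\textit{Step 2:}} The projection $\Sigma\to B$ is smooth at $(0,b_0,e)$.

We use the infinitesimal criterion \cite[17.14.2]{EGA}. Let $T$ be a local Artin $k$-algebra with residue field $k$. Let $\vare\neq0$ be an element of the maximal ideal which is killed by that ideal, and put $\bar T=T/\vare$. We are given a point $(\bar z,\bar b,\bar\gamma)\in\Sigma(\bar T)$ over $(0,b_0,e)$ and a lift $b\in B(T)$ of $\bar b$. We must find $(z,b,\gamma)\in\Sigma(T)$ lifting the given point.

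Choose any lift $z$ of $\bar z$. Since $\cM$ is smooth, $\bar\gamma$ has a lift $\gamma\in\cM(T[t])$. The element $\bar\nu=\alpha(\bar z,\bar b)\bar\gamma\beta(\bar z,\bar b)^{-1}$ has a lift $\nu\in M(n,T)$. Indeed, $\bar\nu$ and the identity modulo $t^{-n}$ glue to a point of $\cM_\infty$ over $T[[t^{-1}]]/(\vare t^{-n})$, and $\cM_\infty$ is smooth. Now
$$\alpha(z,b)\,\gamma\,\beta(z,b)^{-1}\nu^{-1}=1+\vare Y_0\quad\mbox{for some }Y_0\in\fm_K .$$
Let $a\in k^r$, $Y_1\in\Lambda$ and $Y_2\in\fm(n)$. We may replace the three lifts by $z+\vare a$, $\gamma(1+\vare Y_1)$ and $(1+\vare Y_2)\nu$. Because $\vare$ kills the maximal ideal, the effect on $Y_0$ can be computed at the closed point. There $\alpha=\beta=g$ and $\gamma=\nu=e$. So $Y_0$ becomes
$$Y_0\pm d\theta(a)+gY_1-Y_2 ,$$
with the plus sign in the first case and the minus sign in the second. By regularity we can make this zero, which gives the required lift.

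\medskip
Smoothness is an open condition and smooth morphisms are open. The image of $\Sigma$ thus contains a neighbourhood of $b_0$. As $k$ is algebraically closed, the fibres over the $k$-points of this neighbourhood have $k$-points.
\end{proof}

We can now pass from any regular point to any other.

\begin{lem*}
Let $\theta_1,\theta_2$ be pointed families and let $m,n\geq1$ satisfy
\begin{equation}\label{conj}
\theta_1(z)M(m)\theta_1(z)^{-1}\subset M(n)\quad\mbox{for all }z.
\end{equation}
Let $x,y\in M^\circ$. Assume that $y$ is $(n,\theta_1)$-regular and that $x$ is $(m,\theta_2)$-regular. Then there are $z_1,z_2$ with
$$\theta_1(z_1)\theta_2(z_2)x\in M(n)y\Gamma_0 .$$
\end{lem*}

\begin{proof}
Let $\zeta$ be a family over an irreducible variety $B$ which takes the values $x$ and $y$. Apply the first case of Proposition~\ref{openness} at $y$ and the second at $x$. Two nonempty Zariski open subsets of $B$ meet. Hence there are $b,z_1,z_2$, together with $\nu\in M(m)$ and $\gamma\in\Gamma_0$, such that
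$$\theta_1(z_1)\zeta(b)\in M(n)y\Gamma_0\quad\mbox{and}\quad\zeta(b)=\nu\,\theta_2(z_2)x\gamma .$$
Then
$$\theta_1(z_1)\theta_2(z_2)x=\bigl(\theta_1(z_1)\nu^{-1}\theta_1(z_1)^{-1}\bigr)\cdot\theta_1(z_1)\zeta(b)\cdot\gamma^{-1},$$
and the first factor lies in $M(n)$ by \eqref{conj}.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{general}}

Let $H$ be polynomially generated with hull $\bbm$, and let $d=\dim\bbm$. We call $g\in M$ {\it $n$-regular} if
$$\fh+\fm(n)+g\Lambda=\fm_K .$$
By Lemma~\ref{duality}, this means that no nonzero element of $V_n(g)$ annihilates $\fh$.

An $n$-regular element is $(n,\theta)$-regular for some pointed family $\theta$ with values in $H$. To see this, choose polynomial curves $u_1,\dots,u_r$ in $H$ whose derivatives span the finite dimensional $k$-space $\fm_K/(\fm(n)+g\Lambda)$. Then take $\theta(z)=u_1(z_1)\cdots u_r(z_r)$ for $z\in k^r$.

\begin{prop}\label{source}
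If $(*)$ holds, then for every $n\geq1$ the group $H$ contains an $n$-regular element.
\end{prop}

\begin{proof}
Let $V\subset\fm^*$ be the $F$-space of rational functionals which annihilate $\fh$, and let $V_\cO=V\cap\Lambda^*$. The space $\fh$ is $H$-invariant. So for $h\in H$ and $\phi\in\Lambda^*$, the functional $h\phi$ annihilates $\fh$ exactly when $\phi\in V_\cO$. It is therefore enough to find $h\in H$ with
\begin{equation}\label{long}
\deg h\phi\geq n\quad\mbox{for all nonzero }\phi\in V_\cO .
\end{equation}

Choose polynomial curves $u_1,\dots,u_r$ in $H$ whose common fixed vectors in the exterior algebra of $\fm_K^*$ are the fixed vectors of $H$. Let $\rho(s)$ be the coadjoint action of $u_1(s_1)\cdots u_r(s_r)$, where $s\in K^r$, and let $\kappa$ be as in Lemma~\ref{nondiv}. For $w$ in the exterior algebra let $\Pi w$ be the list of the nonconstant coefficients of the polynomial $\rho(s)w$. The map $\Pi$ is $K$-linear, and its kernel consists of the $H$-fixed vectors. By \eqref{gauss}, for $R\geq0$ we have
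\begin{equation}\label{growth}
\sup_{\deg s\leq R}\deg\rho(s)w\geq\max(\deg w,\ R+\deg\Pi w).
\end{equation}

Let $\Delta\subset V$ be a nonzero subspace. We claim that $\Pi w_\Delta\neq0$. Otherwise $\Delta\otimes K$ is $H$-invariant, so $\Delta$ is $\bbm$-invariant by Lemma~\ref{hull}. Its annihilator in $\fm$ then contradicts $(*)$.

Put $c=nd+\kappa d^2$. The vectors $w_\Delta$ of degree less than $c$ lie in a finite dimensional $k$-space, and so do their images under $\Pi$. These images are nonzero, so by \S\ref{ssdeg} their degrees are bounded below. Hence for large $R$ the right side of \eqref{growth} is at least $c$ for all $w=w_\Delta$ with $\Delta\neq0$. Lemma~\ref{nondiv}, with $\lambda=n$, gives \eqref{long}.
\end{proof}

\begin{prop}\label{target}
If $(*)$ holds, then for every $n\geq1$ and $y\in M$ the coset $M(n)y$ contains an $n$-regular element.
\end{prop}

\begin{proof}
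For $\nu\in M(n)$ we have $V_n(\nu y)=\nu V_n(y)$. Thus $\nu y$ is $n$-regular exactly when the $k$-linear map
$$L_\nu:V_n(y)\to\operatorname{Hom}_K(\fh,K),\qquad L_\nu(\phi)=(\nu\phi)|_{\fh},$$
is injective. Choose $\nu$ so that $\ker L_\nu$ has the least possible dimension.

The space $V_n(y)$ is finite dimensional over $k$, so the nonzero values of $L_\nu$ have degrees bounded below. It is also bounded, so $L_{\nu'}\to L_\nu$ uniformly as $\nu'\to\nu$. It follows that $\ker L_{\nu'}\subset\ker L_\nu$ for $\nu'$ near $\nu$. By minimality these kernels are equal.

Let $y\phi\in\ker L_\nu$, with $\phi\in\Lambda^*$. Then $g\phi$ annihilates $\fh$ for all $g$ in a nonempty open subset of $M$. Such a subset is Zariski dense in $\bbm_K$, because $\bbm$ is smooth and connected and $K$ is complete. So the $\bbm_K$-submodule generated by $\phi$ annihilates $\fh$. This submodule is defined over $F$, as $\phi$ is rational. By $(*)$ it is zero. Hence $L_\nu$ is injective.
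\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
The group $M^\circ(M\cap\Gamma)$ is open in $M$, hence closed. By Lemma~\ref{hull}(iii) the set $M^\circ\Gamma$ is closed in $G$. It contains $H\Gamma$, so it remains to show that $M^\circ\subset\overline{H\Gamma}$.

Let $y\in M^\circ$ and $n\geq1$. By Proposition~\ref{target} there are $y'\in M(n)y$ and a pointed family $\theta_1$ with values in $H$ such that $y'$ is $(n,\theta_1)$-regular. By Lemma~\ref{open}, $y'\in M^\circ$. The values of $\theta_1$ and their inverses have bounded degree, so \eqref{compare} gives an $m$ satisfying \eqref{conj}.

By Proposition~\ref{source} there are $x\in H$ and a pointed family $\theta_2$ with values in $H$ such that $x$ is $(m,\theta_2)$-regular. The Basic Lemma shows that $H$ meets $M(n)y'\Gamma_0=M(n)y\Gamma_0$. Thus $H\Gamma$ meets $M(n)y$ for every $n$, and $y\in\overline{H\Gamma}$.
\end{proof}

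For Theorem~\ref{main} we use the following result. In characteristic zero it follows from \cite[\S7]{B}, and in positive characteristic it is due to Nori \cite[Theorem A]{N}. {\it There is $p(N)$ such that the following holds over an algebraically closed field of characteristic zero or larger than $p(N)$. If a Lie subalgebra $\mathfrak{a}\subset\mathfrak{gl}_N$ is spanned by nilpotent matrices, then $\mathfrak{a}$ is the Lie algebra of the algebraic group generated by the exponentials of its nilpotent elements.}

\begin{proof}[Proof of Theorem~\ref{main}]
Replacing $H$ by $g^{-1}Hg$, we assume $g=e$. We verify $(*)$. Let $I\subset\fm$ be an $\bbm$-invariant $F$-subspace with $\fh\subset I\otimes K$. Fix algebraic closures $\bar F\subset\bar K$. Let $\mathcal{N}$ be the variety of nilpotent matrices in $I\otimes\bar F$, and let $\mathfrak{a}$ be the span of $\mathcal{N}(\bar F)$. The space $\mathfrak{a}$ is invariant under $\bbm(\bar F)$, so it is an ideal of $\fm\otimes\bar F$. By the result just quoted, the $\bar F$-group $\bbm'$ generated by $\exp\mathcal{N}(\bar F)$ has dimension $\dim\mathfrak{a}\leq\dim I$.

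If $\{\exp(sY)\}$ is one of the subgroups generating $H$, then $Y\in\fh$, so $sY\in\mathcal{N}(\bar K)$ for all $s\in K$. Therefore $H\subset\bbm'(\bar K)$.

The group $\bbm'$ is stable under $\operatorname{Aut}(\bar F/F)$. In characteristic zero it is thus defined over $F$. In characteristic $p$ it is defined over $F^{1/q}$ for some power $q$ of $p$. Its image under the $q$-th power Frobenius of $\SL_N$ is then defined over $F$. The preimage of this image is an $F$-subgroup scheme with the same $\bar K$-points as $\bbm'$.

In both cases the minimality of the hull gives $\dim\bbm\leq\dim\bbm'\leq\dim I$. Since $\bbm$ is smooth, $I=\fm$. Now Theorem~\ref{general} applies.
\end{proof}

\section{Proof of Theorem~\ref{effective}}

We use \S\ref{ssmodel}--\S\ref{secbasic} with $\bbm=\bbg$, and put $d=\dim\bbg$. By Lemma~\ref{open}, $M^\circ=G$. The letters $c,c_1,c_2,\dots$ denote positive integers depending only on $\bbg\subset\SL_N$ and $u$; the value of $c$ may change.

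We work with the norm and the lattice $\Lambda$ of \S\ref{ssmodel}, and we rescale the parameter of $u$ so that $\deg\xi=0$. These changes alter $R$ and the degrees in (ii) by bounded amounts, which are absorbed in $A$.

For integers $\ell,R\geq1$ define a pointed family, and a new degree on $\fg_K^*$, by
$$\theta_{\ell,R}(z)=u\Bigl(\sum_{-\ell<i\leq R}z_it^i\Bigr),\qquad
\deg_{\ell,R}\phi=\max\bigl(\deg\phi-\ell,\ \deg\phi(\xi)+R\bigr).$$
Complete $\xi$ to an $\fo$-basis of $\Lie\cM_\infty$. Then $\deg_{\ell,R}$ is the degree attached to a rescaling of the dual basis. On $\bigwedge^j\fg_K^*$ it induces
\begin{equation}\label{wedge}
\deg_{\ell,R}w=\max\bigl(\deg w-j\ell,\ \deg\iota_\xi w+R-(j-1)\ell\bigr),
\end{equation}
where $\iota_\xi$ is contraction with $\xi$.

The sum of $\fm(\ell)$ and the image of $d\theta_{\ell,R}$ contains $t^R\fo\,\xi$. By Lemma~\ref{duality} and \eqref{resdeg},
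\begin{equation}\label{criterion}
x\mbox{ is }(\ell,\theta_{\ell,R})\mbox{-regular if }\deg_{\ell,R}x\phi\geq0\mbox{ for all nonzero }\phi\in\Lambda^* .
\end{equation}

\medskip
\textbf{\textit{Step 1:}} There is $c_1$ such that, with $R_1=c_1n$, every coset $M(n)y$ with $\deg y\leq n$ contains an $(n,\theta_{n,R_1})$-regular element.

The $G$-conjugates of $u(K)$ generate a Zariski dense subgroup of $G$, since the Lie algebra of its Zariski closure contains all conjugates of $\xi$. Hence the translates of $\xi$ by this subgroup span $\fg_K$. We can therefore fix conjugates $u_1,\dots,u_r$ of $u$ such that, with $\nu(s)=u_1(s_1)\cdots u_r(s_r)$, the coefficients $\xi_\alpha$ of the polynomial
$$\nu(s)^{-1}\xi=\sum_\alpha\xi_\alpha s^\alpha$$
span $\fg_K$. For $j\geq1$ the map $w\mapsto(\iota_{\xi_\alpha}w)_\alpha$ is then injective on $\bigwedge^j\fg_K^*$. So $\max_\alpha\deg\iota_{\xi_\alpha}w\geq\deg w-c$.

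By \eqref{compare}, $\nu$ maps a ball $\bfr$ about $0$ of radius $-n-c$ into $M(n)$. The group $M(n)$ acts isometrically, and $\iota_\xi(\nu(s)w)=\nu(s)\,\iota_{\nu(s)^{-1}\xi}w$. So \eqref{gauss} gives
$$\sup_{s\in\bfr}\deg\iota_\xi(\nu(s)w)\geq\deg w-cn .$$
For a nonzero subspace $\Delta\subset\fg^*$, the vector $w_\Delta$ is a nonzero vector of a fixed lattice. As $\deg y\leq n$ and $y\in\SL_N(K)$, we have $\deg yw_\Delta\geq-cn$. By \eqref{wedge},
$$\sup_{s\in\bfr}\deg_{n,R_1}\bigl(\nu(s)yw_\Delta\bigr)\geq R_1-cn .$$
For large $c_1$, Lemma~\ref{nondiv} applies with $\lambda=0$ to the coadjoint action of $\nu(s)y$. The claim follows from \eqref{criterion}.

\medskip
\textbf{\textit{Step 2:}} The dichotomy.

The values of $\theta_{n,R_1}$ and their inverses have degree at most $cn$. So \eqref{conj} holds for $\theta_1=\theta_{n,R_1}$ with $m=c_2n$. Note that $m$ does not depend on $y$.

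Let $R\geq An$ with $A\geq c_1$. Consider Lemma~\ref{nondiv} for the coadjoint action of $u(s)g$ on $\Lambda^*$, with the degree $\deg_{m,R}$, the ball $\deg s\leq R$ and $\lambda=0$. The constant $\kappa$ depends only on $\bbg$ and $u$.

Suppose the hypothesis of that lemma holds. By \eqref{criterion} some $x=u(s_0)g$ with $\deg s_0\leq R$ is $(m,\theta_{m,R})$-regular. Let $\deg y\leq n$. Step 1 and the Basic Lemma give $s_1,s_2\in K$ with $\deg s_1\leq R_1$, $\deg s_2\leq R$ and
$$u(s_1+s_2+s_0)g\in M(n)y\Gamma_0 .$$
In view of \eqref{compare}, this is (i).

Suppose instead that the hypothesis fails. By \eqref{wedge} there is a nonzero subspace $\Delta\subset\fg^*$ such that, whenever $\deg s\leq R$,
$$\deg\bigl(u(s)gw_\Delta\bigr)\leq dm+\kappa d^2,\qquad\deg\iota_\xi\bigl(u(s)gw_\Delta\bigr)\leq dm+\kappa d^2-R .$$
Let $W\neq\fg$ be the annihilator of $\Delta$, and let $j=\dim\Delta$. Contraction with a generator of $\bigwedge^d\Lambda$ identifies $\bigwedge^j\fg_K^*$ with $\bigwedge^{d-j}\fg_K$. This identification is $G$-equivariant because $\bbg$ is semisimple. It takes $w_\Delta$ to $w_W$ up to a factor in $k^\times$, and it turns $\iota_\xi$ into exterior multiplication by $\pm\xi$. The two inequalities of (ii) follow, with $c_3n$ in place of $An$.

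\medskip
\textbf{\textit{Step 3:}} If $A$ is large, then $W$ is not $\bbg$-invariant.

Suppose it is. Then $G$ fixes $w_W$. Fix $g_1,\dots,g_d\in G$ such that the $g_i\xi$ form a basis of $\fg_K$. Since $W\neq\fg$ and $w_W$ is a nonzero lattice vector,
$$\max_i\deg g_i(\xi\wedge w_W)=\max_i\deg(g_i\xi\wedge w_W)\geq\deg w_W-c\geq-c_4 .$$
Hence $\deg(\xi\wedge w_W)\geq-c_5$. But Step 2 gives $\deg(\xi\wedge w_W)\leq(c_3-A)n$. This is impossible when $A>c_3+c_5$, and the theorem is proved. \qed

\section{Quadratic forms and products of arithmetic groups}

\begin{proof}[Proof of Corollary~\ref{oppenheim}]
The group $\SO(Q)$ is semisimple, and it is quasi-split as recalled in the proof of Lemma~\ref{open}. Let $H$ be generated by the $K$-points of the unipotent radicals of two opposite Borel subgroups. Then $H$ is polynomially generated and Zariski dense in $\SO(Q)$. Let $\bbm$ be its hull in $\SL_N$.

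In characteristic different from $2$, and for $N\geq3$, the group $\SO_N$ is maximal among proper closed connected subgroups of $\SL_N$, see \cite{Se}. So $\bbm_K$ is $\SO(Q)$ or $\SL_N$. In the first case the space of $\bbm$-invariant quadratic forms is defined over $F$ and its $K$-span is $KQ$. This contradicts the assumption on $Q$. Thus $\bbm=\SL_N$.

Every proper $\SL_N$-invariant subspace of $\mathfrak{sl}_N$ consists of scalar matrices, while $\fh$ contains a nonzero nilpotent matrix. So $(*)$ holds. By Theorem~\ref{general} and Lemma~\ref{open}, $H\Gamma$ is dense in $\SL_N(K)$, where $\Gamma=\SL_N(\cO)$.

Let $e_1$ be the first basis vector. Then $Q(\Gamma e_1)=Q(H\Gamma e_1)$ is dense in $Q(K^N\setminus\{0\})$. As $K$ is $C_1$, the form $Q$ is isotropic, so the last set is $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{product}]
Let $H\subset G_1\times G_2$ be the graph of $\tau$ and let $\Gamma=\Gamma_1\times\Gamma_2$. A conjugate of $H$ is the graph of another isomorphism, so it suffices to consider the orbit of the identity coset. By Lemma~\ref{open}, $H$ is polynomially generated. Let $\bbm$ be its hull.

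The group $\bbm_K$ contains the graph of $\tau$. Its intersection with the first factor is therefore normal in that factor, so it is finite or the whole factor. If it is finite, then $\bbm_K$ equals the graph, since it is smooth and connected of the same dimension. In this case $\tau$ is defined over $F$, and $H\Gamma$ is closed by Lemma~\ref{hull}.

Otherwise $\bbm=\bbg_1\times\bbg_2$, and we check $(*)$ after extending scalars to $\bar K$. For a simply connected group, an invariant subspace of the Lie algebra which contains all root spaces is the whole algebra. Indeed such a subspace is an ideal, so it contains the brackets of opposite root vectors. These span the Lie algebra of a maximal torus.

Now $\fh$ is invariant under the graph and contains the Lie algebras of two opposite maximal unipotent subgroups of it. So $\fh$ is the full Lie algebra of the graph. An $\bbm$-invariant subspace containing $\fh$ then contains $(aY-Y,0)$ for all $Y\in\Lie\bbg_1$ and all $a$ in a maximal torus of $\bbg_1$. Hence it contains the root spaces of the first factor, and so the whole first factor. The same holds for the second factor, which proves $(*)$.

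By Theorem~\ref{general} and Lemma~\ref{open}, $H\Gamma$ is dense in $G_1\times G_2$. Its image under the continuous surjection $(g_1,g_2)\mapsto\tau(g_1)^{-1}g_2$ is $\tau(\Gamma_1)\Gamma_2$, which is therefore dense in $G_2$.
\end{proof}

\end{document}
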